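\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\title{Effective Dynamics of Magnetic Vortices for All Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{{\cal E}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cC}{{\cal C}}
\newcommand{\sE}{{\mathsf E}}
\newcommand{\e}{\epsilon}
\newcommand{\se}{\sqrt{\epsilon}}
\newcommand{\La}{\Lambda}
\newcommand{\g}{\gamma}
\newcommand{\w}{\omega}
\newcommand{\p}{\partial}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ls}{\lesssim}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\pf}[1]{\medskip\noindent{\bf #1}: }
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\im}{Im}
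\DeclareMathOperator{\re}{Re}

\begin{document}
\maketitle

\begin{abstract}
We consider the Type II Abelian Higgs model in the plane, with data near a
collection of widely separated, slowly moving vortices of the same sign.
Gustafson and Sigal derived Newton's law for the vortex centres up to times of order
$\e^{-1/2}\log(1/\e)$, where $\e$ is the size of the force, with an error that grows
exponentially. We prove an estimate for all $t\ge0$, in which the error grows at most
polynomially and then stops growing. If the initial diameter is $O(\log(1/\e))$,
the error stays forever within a constant multiple of the size allowed at time zero.
For any diameter, each vortex has an asymptotic velocity. The main tool is the
almost positivity of the time-averaged pressure of a finite-energy solution.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the long-time motion of magnetic vortices in the Abelian Higgs
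model. In the temporal gauge the model consists of the wave equations
\begin{equation}\label{eq:mh}
\begin{split}
 \p_t^2\psi&=\Delta_A\psi+\lambda(1-|\psi|^2)\psi,\\
 \p_t^2A&=-\curl^2A+\im(\bar\psi\nabla_A\psi)
\end{split}
\end{equation}
for $u=(\psi,A):\R\times\R^2\to\C\times\R^2$, with $\nabla_A=\nabla-\ii A$, and of
Gauss's law
\begin{equation}\label{eq:gauss}
 \dv\p_tA=\im(\bar\psi\,\p_t\psi),
\end{equation}
which is preserved by (\ref{eq:mh}). In terms of the Ginzburg-Landau energy
\[
 \E(u)=\int e_0(u),\qquad
 e_0=\tfrac12|\nabla_A\psi|^2+\tfrac12B^2+\tfrac\lambda4(|\psi|^2-1)^2,\qquad B=\curl A,
\]
equations (\ref{eq:mh}) read $\ddot u=-\E'(u)$. For each degree $n$ there is an
equivariant static solution $(\psi^{(n)},A^{(n)})$, the $n$-vortex. We work in the
Type II regime $\lambda>1/2$, where vortices of the same sign repel.

Gluing $m$ one-vortices at distant points $z=(z_1,\dots,z_m)$, in a gauge $\chi$,
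gives a field $v_{z,\chi}$ of energy $m\g+W(z)$. Here $\g$ is the energy of one vortex.
Suppose that $W$ and the squared vortex velocities are $O(\e)$, and put
\[
 \La:=\log(1/\e).
\]
Gustafson and Sigal \cite[Theorem 2]{GS} proved that a solution starting at distance
$O(\e\La^{1/2})$ from such a configuration remains close to some $v_{z(t),\chi(t)}$, with
\begin{equation}\label{eq:newton}
 \g\ddot z_j\approx-\nabla_{z_j}W(z),
\end{equation}
for times up to order $\e^{-1/2}\La$. In that time the vortices travel only a distance
of order $\La$. For the gradient flow of $\E$, where the remainder is damped, they obtained
a result for all time.

We obtain an all-time result for the undamped equations. Let $D$ be $\La$ plus the
diameter of the initial configuration. We show that for all $t\ge0$
\begin{equation}\label{eq:informal}
 u(t)=v_{z(t),\chi(t)}+O\Big(\e\La^{1/2}\Big(1+\frac{\min(D,\se\,t)}{\La}\Big)^{\nu}\Big),
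\end{equation}
where $\nu$ depends only on $\lambda$ and $m$. The error in the force is the square of the
error in (\ref{eq:informal}). We also show that $z_j(t)/t$ converges as $t\to\infty$.
The table compares the estimates.

\begin{center}
\begin{tabular}{|l|l|l|l|}\hline
 &Times&Remainder&Error in the force\\ \hline
\cite{GS}&$t\ls\e^{-1/2}\La$&$\e\La^{1/2}e^{C\se t}$&$\e^{3/2}\La^{1/2}e^{C\se t}$\\
Here, any $D$&all $t$&$\e\La^{1/2}(1+\se t/\La)^\nu$&$\e^2\La(1+\se t/\La)^{2\nu}$\\
Here, $D\ls\La$&all $t$&$\e\La^{1/2}$&$\e^2\La$\\ \hline
\end{tabular}
\end{center}

\noindent
We do not prove that the last line holds uniformly in $D$; see Remark~\ref{rem:open}.

Conservation of energy alone bounds the remainder by $\se$. Radiation of that size can exert
a force as large as $\nabla W$, so the task is to show that the kinetic energy of the
vortices never turns into radiation. The physical reason is that radiation has nonnegative
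pressure, and so loses energy between receding vortices. The pressure, however, has no pointwise
sign, and linearizing leaves cubic errors with a non-integrable factor $1/t$.
Proposition~\ref{prop:pressure} shows that the averaged pressure of the {\it nonlinear}
field is nonnegative up to a negative power of the averaging scale. It needs no smallness,
no dispersive estimate and no information on internal modes.

We now discuss earlier work. Stability of a single vortex was proved in \cite{GS0,G}.
Asymptotic stability of the one-vortex at critical coupling, under equivariant perturbations, was
proved recently in \cite{LPPSS}. Slow multi-vortex motion at or near critical coupling is
treated, on finite time intervals, in \cite{S,GJ}. For widely separated Type II vortices
we know of no improvement on \cite{GS}, whose static estimates we use. The closest results
for other models concern kinks on the line \cite{JKL,JL,Mo}. In particular,
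Moutinho \cite{Mo} bounds the growth of the remainder for two $\phi^6$ kinks by
$\exp(C\se t/\La)$. Conditional asymptotic stability of Klein-Gordon multi-solitons is
proved by dispersive methods in \cite{CJ}.

Several ideas are borrowed. The corrected momenta of Lemma~\ref{lem:mom} adapt those of
Jendrej, Kowalczyk and Lawrie \cite{JKL}. Almost monotone localized conservation laws come from
Martel, Merle and Tsai \cite{MMT}; see \cite{CM} for energy-momentum functionals for
Klein-Gordon multi-solitons. The induction in Lemma~\ref{lem:lines} follows the
splitting into non-interacting subfamilies used for hard balls by Burdzy and Duarte
\cite{BD,B}. The Fourier argument in the appendix is of compensated compactness type
\cite{T}. We have not found Proposition~\ref{prop:pressure} in the literature.

Section~\ref{sec:pre} contains preliminaries and the precise statements. The theorems are proved in
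Section~\ref{sec:proofs}, from lemmas established in Section~\ref{sec:key}. One local
estimate is left to the appendix.

\bigskip
\noindent{\bf Notation.} For $X,Y\in\C\times\R^2$ we write
$X\cdot Y=\re(\bar X_\psi Y_\psi)+X_A\cdot Y_A$ and $\lan X,Y\ran=\int X\cdot Y$.
The indices $j,l$ label vortices and $i,k$ label coordinates. We put $z_{jl}=z_j-z_l$ and
$\hat z_{jl}=z_{jl}/|z_{jl}|$, while $z_j^k$ is the $k$-th coordinate of $z_j$.
Unless stated otherwise, the positive constants $c$, $C$ and those implied by $\ls$ depend only on
$\lambda$ and $m$.

\section{Ginzburg-Landau preliminaries and results}\label{sec:pre}

\subsection{The equations and their conservation laws}

Let $X^{(n)}=(\psi^{(n)},A^{(n)})+H^1$. As in \cite{GS}, a {\it solution} is understood to satisfy
$(u,\dot u)\in C^1(\R;X^{(n)}\times L^2)$; see \cite{BM} for the existence theory.
It is also required to satisfy (\ref{eq:gauss}). By elliptic regularity, $\nabla_A\psi$, $B$ and $\dot u$
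are then continuous with values in $H^1$, which justifies the computations below.
None of our constants depends on these higher norms.

Infinitesimal gauge transformations and covariant translations are given by
\[
 G_u\zeta=(\ii\zeta\psi,\nabla\zeta),\qquad
 \cD_ku=\big((\p_k-\ii A_k)\psi,\ (\p_kA_i-\p_iA_k)_{i=1,2}\big).
\]
We have $G_u^*X=\im(\bar\psi X_\psi)-\dv X_A$, so Gauss's law says $G_u^*\dot u=0$.
The energy density, momentum density and stress tensor are
\begin{gather*}
 e=\tfrac12|\dot u|^2+e_0(u),\qquad P_k=-\dot u\cdot\cD_ku,\qquad
 \Pi_{ik}=S_{ik}(u)+\Theta_{ik}(\dot u),\\
 S_{ik}(u)=\cD_iu\cdot\cD_ku-\delta_{ik}e_0(u),\qquad
 \Theta_{ik}(\dot u)=\tfrac12\delta_{ik}|\dot u|^2-\dot A_i\dot A_k .
\end{gather*}
Every smooth field satisfies
\begin{equation}\label{eq:inner}
 \textstyle\sum_i\p_iS_{ik}(u)=-\E'(u)\cdot\cD_ku ,
\end{equation}
and for solutions (\ref{eq:mh}) and (\ref{eq:gauss}) give
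\begin{equation}\label{eq:cons}
 \textstyle\p_te+\dv P=0,\qquad \p_tP_k+\sum_i\p_i\Pi_{ik}=0 .
\end{equation}
Hence $\cH=\int e$ and $\int P$ are conserved. Also $|\Pi|\ls e$ and $|P|\le e$.
The last inequality implies that energy propagates with speed at most one.

\subsection{Multi-vortex configurations}

Let $(\psi_j,A_j)=(\psi^{(1)},A^{(1)})(\cdot-z_j)$ and $B_j=\curl A_j$. Vortices of degree
$-1$ are obtained by $(\psi,A)\mapsto(\bar\psi,-A)$. Following \cite{GS}, for
$\chi\in\sum_jz_j\cdot A_j+H^2$ set
\[
 v=v_{z,\chi}=(\psi_v,A_v)=\Big(e^{\ii\chi}\prod_j\psi_j,\ \sum_jA_j+\nabla\chi\Big),
\]
\[
 R(z)=\min_{j\ne l}|z_{jl}|,\qquad \g=\E(\psi^{(1)},A^{(1)}),\qquad
 W(z)=\E(v)-m\g,\qquad L=\E''(v).
\]
Perturbations of $v$ are measured in the gauge-invariant $H^1$ norm
\[
 \|\xi\|_v^2=\|\xi\|_2^2+\|\nabla_{A_v}\xi_\psi\|_2^2+\|\nabla\xi_A\|_2^2 .
\]
By the diamagnetic and Sobolev inequalities it controls $\|\xi\|_r$ for $2\le r<\infty$.
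The approximate translational zero-modes are
\[
 T_{jk}=\p_{z_j^k}v+G_v(A_j^k)
 =-\Big(e^{\ii\chi}(\p_k-\ii A_j^k)\psi_j\prod_{l\ne j}\psi_l,\
 (\p_kA_j^i-\p_iA_j^k)_{i}\Big).
\]
They satisfy $\sum_jT_{jk}=-\cD_kv$ and $\p_{z^k_j}W=\lan\E'(v),T_{jk}\ran$.
For $p\in\R^{2m}$ we write $p\cdot T=\sum p_j^kT_{jk}$.

Let $F(z,\chi)$ be a gauge covariant expression, such as $T_{jk}$ or $\E'(v)$. Put
$\p^A_{jk}F=\p_{z_j^k}F+(\ii A_j^kF_\psi,0)$. Along a path $(z(t),\chi(t))$,
\begin{equation}\label{eq:dt}
 \dot v=\dot z\cdot T+G_v\alpha,\qquad
 \dot F=\dot z\cdot\p^AF+(\ii\alpha F_\psi,0),\qquad
 \alpha:=\dot\chi-\sum_j\dot z_j\cdot A_j .
\end{equation}

Set $\w(r)=e^{-r}(1+r)^{-1/2}$ and $\w_j(x)=\w(|x-z_j|)$. Since $\lambda>1/2$, the
functions $1-|\psi_j|^2$, $B_j$ and $\nabla_{A_j}\psi_j$ are $O(\w_j)$ (\cite{P}; see
\cite[Section 1]{GS}). By the equations for the vortex profiles, so are their (covariant)
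derivatives. We take the following facts from \cite[Lemmas 7, 11, 12 and Section 4.4]{GS}.

\begin{prop}[\cite{GS}]\label{prop:GS}
Let $\lambda>1/2$ and let $R=R(z)$ be large.
\begin{enumerate}
\item $W$ is comparable to $\w(R)$, and for some $c_*>0$, as $R\to\infty$,
\[
 \nabla_{z_j}W=-c_*\sum_{l\ne j}\w(|z_{jl}|)\hat z_{jl}+o(W).
\]
\item For $j\ne l$, $\|\w_j\w_l\|_1\ls RW$ and $\|\w_j\w_l\|_2\ls R^{1/4}W$.
\item If $G_v^*\xi=0$ and $\lan\xi,T_{jk}\ran=0$ for all $j,k$, then
$\lan\xi,L\xi\ran\ge c\|\xi\|_v^2$.
\end{enumerate}
\end{prop}
Part 3 is gauge covariant, and for $\chi=0$ our norm is uniformly equivalent to the usual one.
The following consequences are derived in Section~\ref{sec:static}.

\begin{lem}[static properties]\label{lem:static}
For $R$ large:
\begin{enumerate}
\item $\|\E'(v)\|_2+\|LT_{jk}\|_2+\|G_v^*T_{jk}\|_2\ls R^{1/4}W$.
\item $\lan T_{jk},T_{li}\ran=\g\delta_{jl}\delta_{ki}+O(RW)$.
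\item Suppose a subconfiguration $z_\cC=(z_j)_{j\in\cC}$ lies at distance at least $d$ from the other
centres. Then $\nabla_{z_j}W(z)=\nabla_{z_j}W(z_\cC)+O(e^{-d/2})$ for $j\in\cC$, and
$\sum_{j\in\cC}\nabla_{z_j}W(z)=O(e^{-d/2})$.
\item $z\cdot\nabla W\le-cRW$.
\end{enumerate}
\end{lem}

\subsection{Main results}

\begin{thm}\label{thm:1}
Let $\lambda>1/2$ and $m\ge2$. There are $\e_0,C,\nu>0$ with the following property.
Let $0<\e<\e_0$ and $0\le\delta\le\se$, and let $u$ be a solution such that, with
$v^0=v_{z^0,\chi^0}$,
\[
 \|u(0)-v^0\|_{v^0}+\|\dot u(0)-p^0\cdot T\|_2\le\delta,\qquad \w(R(z^0))+|p^0|^2\le\e .
\]
Put $D=\La+\max_{j,l}|z^0_j-z^0_l|$ and
\[
 \rho(t)=\min\Big\{\se,\ \ (\delta+\e\La^{1/2})
 \Big(1+\frac{\min(D,\se\,t)}{\La}\Big)^{\nu}\Big\}.
\]
Then there is a $C^1$ path $(z(t),\chi(t),p(t))$, with
$|z(0)-z^0|+|p(0)-p^0|\le C\rho(0)$, such that for all $t\ge0$ we have $W(z)+|p|^2\le C\e$ and
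\begin{gather}
 \|u-v_{z,\chi}\|_v+\|\dot u-p\cdot T\|_2\le C\rho(t),\label{eq:bound}\\
 \se\,|\dot z-p|+|\g\dot p+\nabla W(z)|\le C\rho(t)^2,\label{eq:law}\\
 \Big\|\dot\chi-\sum_j\dot z_j\cdot A_j\Big\|_{H^1}\le C\se\,\rho(t).\notag
\end{gather}
The reduced energy $h=\frac\g2|p|^2+W(z)$ satisfies $|h(t)-h(0)|\le C\rho(t)^2$.
\end{thm}

\begin{thm}\label{thm:2}
Under the same hypotheses the limit $V=\lim_{t\to\infty}z(t)/t$ exists. Moreover, for all $t>0$,
\begin{gather*}
 |\dot z(t)-V|+W(z(t))^{1/2}\le C\big(\rho(\infty)+D/t\big),\\
 \big|\tfrac\g2|V|^2-\tfrac\g2|p^0|^2-W(z^0)\big|\le C\se\,\rho(\infty).
\end{gather*}
\end{thm}

\begin{rem}
Take $\delta=\e\La^{1/2}$, as in \cite{GS}. If $D\le K\La$, then
$\rho(t)\le C_K\delta$ for all $t$. The order of (\ref{eq:bound}) is then optimal, since the
remainder can have size $\delta$ at $t=0$. For arbitrary $D$ the same bound holds on the whole time
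interval of \cite{GS}. With $a=1/(5\nu)$, both $\dot z-p$ and $\g\dot p+\nabla W$ are $o(\e)$
for all time if $D\le\e^{-a}$, and up to time $\e^{-1/2-a}$ for any $D$.
\end{rem}

\begin{rem}
The formulation in \cite{GS} also admits data that violate Gauss's law, through an extra gauge
component of the momentum. Such data contain a frozen external charge, which destroys the conservation of
momentum, and we do not treat them.
\end{rem}

\begin{rem}\label{rem:open}
We do not know whether one can take $\nu=0$. The factor allows for the heating of radiation caught between
vortices that approach each other from far away. A light ball bouncing between two heavy
ones conserves energy and momentum, has positive pressure, and is heated in this way. So a proof that
$\nu=0$ should require a non-trapping estimate. When $D$ exceeds a large power of $1/\e$,
our bounds at late times reduce to $\rho=\se$ and the existence of $V$.
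\end{rem}

\section{Proofs}\label{sec:proofs}

We assume the hypotheses of Theorem~\ref{thm:1}, with $\e$ small. From now on $o(1)$ refers to
$\e\to0$, and $\rho_0=\delta+\e\La^{1/2}$.

\subsection{Splitting}

Let $u=v+\xi$ with $\|\xi\|_v\le1$. The quantities $\cD_ku$, $\nabla_A\psi$, $B$ and
$|\psi|^2-1$ are polynomials of degree at most two in $\xi$. Their linear and quadratic parts have $L^2$ norms
$O(\|\xi\|_v)$ and $O(\|\xi\|_v^2)$. H\"older's inequality also gives
\begin{equation}\label{eq:nl}
 \|\E'(u)-\E'(v)-L\xi\|_{4/3}\ls\|\xi\|_v^2 .
\end{equation}
By Lemma~\ref{lem:static},
\begin{equation}\label{eq:taylor}
 \cH-m\g=\tfrac12\|\dot u\|_2^2+W+\tfrac12\lan\xi,L\xi\ran
 +O\big(R^{1/4}W\|\xi\|_v+\|\xi\|_v^3\big).
\end{equation}

\begin{prop}[coordinates]\label{prop:split}
There is a $C^1$ path $(z(t),\chi(t))$, $t\ge0$, such that $\xi=u-v_{z,\chi}$ satisfies
\begin{equation}\label{eq:orth}
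 G_v^*\xi=0,\qquad\lan\xi,T_{jk}\ran=0 .
\end{equation}
Define
\[
 q_j^k=\g^{-1}\lan\dot u,T_{jk}\ran,\qquad\eta=\dot u-q\cdot T,\qquad
 N=\|\xi\|_v+\|\eta\|_2+\e\La^{1/2}.
\]
Then $|z(0)-z^0|+|q(0)-p^0|+N(0)\ls\rho_0$, and for all $t\ge0$
\begin{gather}
 W+\|\dot u\|_2^2+|\dot z|^2+N^2\ls\e,\label{eq:orb}\\
 \|\alpha\|_{H^1}\ls\se N,\qquad|\dot z-q|\ls N^2/\se,\qquad|\dot q|\ls\e .\label{eq:mod}
\end{gather}
\end{prop}

\pf{Proof}
Parametrize the configurations near a given $(z,\chi)$ by $z'=z+y$ and
$\chi'=\chi+\sum y_j\cdot A^{(1)}(\cdot-z_j')+\zeta$, with $(y,\zeta)\in\R^{2m}\times H^2$.
The conditions (\ref{eq:orth}) define a map into $\R^{2m}\times L^2$. Its derivatives up to
order two are bounded uniformly, when $u-v$ is measured in $\|\cdot\|_v$. By Lemma~\ref{lem:static},
its derivative in $(y,\zeta)$ at $u=v$ is a small perturbation of $-{\rm diag}(\g,K)$, where
$K=G_v^*G_v=-\Delta+|\psi_v|^2$. For large $R$ we have $K\ge c(1-\Delta)$.
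The implicit function theorem therefore gives (\ref{eq:orth}) in a neighbourhood of $v$ of fixed size,
with $|y|+\|\zeta\|_{H^2}\ls\|u-v\|_v$. This also gives the bound at $t=0$.

Applied to $v^0$, (\ref{eq:taylor}) shows that $\cH-m\g\ls\e$. As long as the decomposition exists,
(\ref{eq:taylor}) and Proposition~\ref{prop:GS} give
$W+\|\dot u\|_2^2+\|\xi\|_v^2\ls\e$. Hence it exists for all $t\ge0$. In particular,
\begin{equation}\label{eq:R}
 R\ge0.99\La,\qquad R^aW\ls\La^aW+\e^3\ls\e\La^a\quad(0\le a\le1).
\end{equation}

Differentiate (\ref{eq:orth}), using (\ref{eq:dt}) and Gauss's law in the form
$G_v^*\dot u=-\im(\bar\xi_\psi\dot\psi)$. This gives
\begin{gather*}
 K\alpha=-G_v^*(\dot z\cdot T)-\im\big(\bar\xi_\psi(\dot\psi+\dot\psi_v)\big),\\
 \lan\dot z\cdot T,T_{jk}\ran=\g q_j^k-\lan\alpha,G_v^*T_{jk}\ran+\lan\xi,\dot T_{jk}\ran .
\end{gather*}
Here $\|\dot\psi_v\|_2+\|\dot T_{jk}\|_2\ls|\dot z|+\|\alpha\|_2$. We estimate the first equation in
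$H^{-1}\supset L^{4/3}$. Together the two equations give first $|\dot z|+\|\alpha\|_{H^1}\ls\se$, then
$\|\alpha\|_{H^1}\ls\se N$, and then $|\dot z-q|\ls\se(N+\e\La)\ls N^2/\se$.
Finally, $\g\dot q^k_j=-\lan\E'(u),T_{jk}\ran+\lan\dot u,\dot T_{jk}\ran=O(\e)$ by
(\ref{eq:nl}), Lemma~\ref{lem:static} and $|\nabla W|\ls\e$. $\Box$

\subsection{Effective dynamics}

A small correction of $q$ satisfies a much more accurate equation. The next lemma is proved
in Section~\ref{sec:mom}.

\begin{lem}[corrected momenta]\label{lem:mom}
There is a $C^1$ function $p(t)\in\R^{2m}$ with
\[
 |p-q|\ls\se N,\qquad|\dot z-p|\ls\frac{N^2}{\se},\qquad
 |\g\dot p+\nabla W|\ls\Big(\frac1\La+\frac W\e\Big)N^2 .
\]
\end{lem}
Apart from its last sentence, Theorem~\ref{thm:1} is thus reduced to the bound $N(t)\ls\rho(t)$.

\subsection{Energy estimates}

Let $\sigma$ be smooth and convex, with $\sigma(r)=0$ for $r\le-1/4$ and $\sigma''(r)=0$ for $r\ge1/4$.
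A {\it gap} in the direction $i$ is a pair of affine functions of time: a midpoint $y(t)$ and a
width $d(t)>0$, with $|\dot y|,|\dot d|\le1$. To a gap we attach
\[
 s(t,x)=\dot d\,d\,\sigma\Big(\frac{x_i-y}{d}\Big),\quad
 \cM(t)=\int(P_i\,\p_is+e\,\p_ts)\,dx,\quad
 \sE(t)=\int_{|x_i-y|\le d/3}e\,dx
\]
(no sum over $i$). The following lemma is proved in Section~\ref{sec:mono}.

\begin{lem}[monotonicity]\label{lem:mono}
We have $|\dot\cM|\le C|\dot d|\,d^{-1}\sE$. If $\dot d\ge0$, $d(t_1)\ge C$ and $t_2\ge t_1$, then
\[
 \cM(t_2)\ge\cM(t_1)-C\,d(t_1)^{-c}\sup_{[t_1,t_2]}\sE .
\]
The constants depend only on $\lambda$, $\sigma$ and an upper bound for $\cH$.
\end{lem}

Now fix $\sigma$ with $\sigma(r)=r$ for $r\ge1/4$. A {\it frame} on a time interval consists of a
vector $\mathbf c^0\in\R^2$ and at most $2m$ gaps. We require $|\mathbf c^0|,|\dot y|,|\dot d|\ls\se$ and
$d\ge\La$, and that the vortices stay out of the gaps:
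\begin{equation}\label{eq:clear}
 |z_j^i(t)-y(t)|\ge d(t)/3+10\La\qquad\mbox{for all }j .
\end{equation}
Define $\mathbf c_j\in\R^2$ by adding to the $i$-th coordinate of $\mathbf c^0$ the numbers $\dot d$
of all gaps in the direction $i$ with $y<z^i_j$. The vector $\mathbf c=(\mathbf c_j)$ is constant in time. Put
\[
 h_{\mathbf c}=\tfrac\g2|p-\mathbf c|^2+W(z).
\]

\begin{prop}[energy inequality]\label{prop:energy}
For any frame on $[t_1,t_2]$,
\[
 cN(t_2)^2+h_{\mathbf c}(t_2)-h_{\mathbf c}(t_1)\le CN(t_1)^2+o(1)\sup_{[t_1,t_2]}N^2
 +C\sum_{\dot d<0}\int_{t_1}^{t_2}\frac{|\dot d|}{d}N^2dt .
\]
Moreover $|h(t)-h(0)|\ls N(t)^2+N(0)^2$.
\end{prop}

\pf{Proof}
Summing over the gaps, set
\[
 {\cal G}=\cH-\mathbf c^0\cdot\int P-\sum\cM=\cH+\int(X_0e-X\cdot P),
\]
where $X_0=-\sum\p_ts$ and $X=\mathbf c^0+\sum\nabla s$. Since $\sigma'$ and $\sigma-r\sigma'$ are bounded,
$|X_0|\ls\e$ and $|X|\ls\se$. By (\ref{eq:clear}), on the disc $|x-z_j|\le10\La$ we have $X=\mathbf c_j$,
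and $X_0$ equals a constant that does not depend on time.

In $L^1$, the density $e$ differs from the sum of the $m$ single-vortex densities by
$O(\e\La+N)$. Also $P_k=\sum_j\dot u\cdot T_{jk}+O_{L^1}(\se N)$. Therefore
\[
 \int X_0e={\rm const}+O(\e^2\La+\e N),\qquad\int X\cdot P=\g\,\mathbf c\cdot q+O(\e N).
\]
Next, $\|\dot u\|_2^2=\|\eta\|_2^2+2\g|q|^2-\|q\cdot T\|_2^2=\|\eta\|_2^2+\g|q|^2+O(\e^2\La)$.
We insert these expressions and (\ref{eq:taylor}) in ${\cal G}$, and replace $q$ by $p$ at a cost $O(\e N)$.
Since $\e\La^{1/4}N=o(1)N^2$, we obtain
\begin{equation}\label{eq:G}
 {\cal G}={\rm const}+h_{\mathbf c}+\tfrac12\|\eta\|_2^2+\tfrac12\lan\xi,L\xi\ran+O(\e^2\La)+o(1)N^2 .
\end{equation}
By (\ref{eq:clear}), each gap has $\sE\ls N^2$. The first claim now follows from Lemma~\ref{lem:mono},
coercivity and $\e^2\La\le N(t_1)^2$. The second is (\ref{eq:G}) for ${\cal G}=\cH$. $\Box$

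\subsection{Motion of the centres}

To choose frames we need to know how the centres move. Consider $n\le m$ centres and a function
$b(t)\in\R^{2n}$ on a compact interval $J$, such that
\begin{equation}\label{eq:ode}
 \g\dot b=-\nabla W(z),\quad|\dot z-b|\le\varrho,\quad R(z)\ge\La/2,\quad
 \varrho\ge\e,\quad\varrho|J|\le\kappa\La .
\end{equation}
Here $\kappa\in(0,1)$ is a sufficiently small constant. The next two lemmas are proved in Section~\ref{sec:ode}.

\begin{lem}[repulsion]\label{lem:rep}
Assume (\ref{eq:ode}), and let $t,t_*\in J$. Then
\begin{enumerate}
\item $\int_JW\ls\sup_J|b|+\varrho$;
\item $\sup_J(|b|+W^{1/2})\ls\inf_J(|b|+W^{1/2})+\varrho$;
\item with $D_*=|z(t_*)|+\La$,
\[
 |z-(t-t_*)\dot z|+|t-t_*|W^{1/2}\ls D_*,\qquad\int_J|t-t_*|W\ls D_*^2/\La .
\]
\end{enumerate}
\end{lem}

\begin{lem}[piecewise straight motion]\label{lem:lines}
Assume (\ref{eq:ode}). Then $J$ can be divided into at most $C$ intervals $I$, each containing a time
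$t_I$ such that $\int_I|\dot z(t)-\dot z(t_I)|\,dt\le C\La$.
\end{lem}

\subsection{The first time interval}\label{sec:first}

Fix $T\in(0,\infty]$ and put
\[
 \Gamma=1+\frac{\min(D,\se\,T)}\La,\qquad\varrho=C_1\Gamma^{\nu_1}\rho_0,\qquad T_0=\frac{\kappa\La}\varrho .
\]
The constants $C_1,\nu_1\ge1$ will be chosen below. Assume that $\varrho\le\kappa\se$. Measuring positions from
$z_1(0)$, we claim that
\begin{equation}\label{eq:first}
 N\le\varrho,\qquad|z-t\dot z|+tW^{1/2}\ls D\qquad\mbox{for }0\le t\le\min(T,T_0).
\end{equation}

Define $b$ by $\g\dot b=-\nabla W(z)$ and $b(0)=p(0)$. Suppose that $N\le\varrho$ and $|\dot z-b|\le\varrho$ on an
interval $J=[0,T']$ with $T'\le\min(T,T_0)$. If $C_1$ is large and $\kappa$ is small, both
inequalities hold strictly at $t=0$. We shall improve both on $J$, with constants independent of $C_1$ and $\nu_1$.

Since (\ref{eq:ode}) holds, Lemma~\ref{lem:rep} gives the second bound in (\ref{eq:first}) on $J$, and
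\begin{equation}\label{eq:intW}
 \int_JW\ls\se .
\end{equation}
Then Lemma~\ref{lem:mom} gives
\[
 |\dot z-b|\le|\dot z-p|+|p-b|\ls\varrho^2\big(\e^{-1/2}+T_0/\La\big)\ls\kappa\varrho .
\]
We fix $\kappa$ so small that this is at most $\varrho/2$.

To improve the bound on $N$, take an interval $I$ from Lemma~\ref{lem:lines}. Put
$\beta=\dot z(t_I)$ and $\ell(t)=z(t_I)+(t-t_I)\beta$. Then $|z-\ell|\le C_2\La$ on $I$. Let $a=6(C_2+10)$.
Cut $I$ at the times when a non-constant difference $\ell_j^i-\ell_l^i$ equals $0$ or $\pm a\La$.
This produces a bounded number of intervals $[t_1,t_2]$. On each of them, for $i=1,2$, the lines
$\ell^i_1,\dots,\ell^i_m$ keep their order.

Each pair of consecutive lines has a midpoint $y$ and a distance $d$. Either $d\ge a\La$ throughout
$[t_1,t_2]$, and we call the pair {\it wide}, or else $d\le a\La$ throughout, and we call it {\it narrow}.
We take the wide pairs as gaps, and the slope of the lowest line in the direction $i$ as the $i$-th coordinate of
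$\mathbf c^0$. The choice of $a$ gives (\ref{eq:clear}), so this is a frame.

We have $|\mathbf c-\beta|\ls\sum_{\rm narrow}|\dot d|$, and $\int|\dot d|\,dt\le a\La$ for each narrow pair.
Also $|p-\dot z|\ls\varrho$. Hence
\begin{equation}\label{eq:intp}
 \int_{t_1}^{t_2}|p-\mathbf c|\,dt\ls\La .
\end{equation}
Now
\[
 \dot h_{\mathbf c}=(p-\mathbf c)\cdot(\g\dot p+\nabla W)+(\dot z-p)\cdot\nabla W+\mathbf c\cdot\nabla W .
\]
The centres on the two sides of a gap are at least $20\La$ apart. So the last term is $O(\e^{10})$,
by translation invariance and Lemma~\ref{lem:static}(3). Lemma~\ref{lem:mom} then gives
\[
 |\dot h_{\mathbf c}|\ls\Big(\frac{|p-\mathbf c|}\La+\frac W{\se}\Big)N^2+\e^{10}.
\]
By (\ref{eq:intW}) and (\ref{eq:intp}), the coefficient of $N^2$ has a bounded integral. The term $\e^{10}$ is
negligible because $T_0\le\La/\e$.

It remains to consider the gaps with $\dot d<0$. The second bound in (\ref{eq:first}), at time $t_I$, gives
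$\ell(t)=t\beta+O(D)$. So for such a gap $d=t\dot d+O(D)\le CD$. Also $d(t_1)-d(t_2)\ls\se\,T$ and
$d(t_2)\ge\La$. Therefore
\[
 \int_{t_1}^{t_2}\frac{|\dot d|}d\,dt=\log\frac{d(t_1)}{d(t_2)}\le\log(C\Gamma).
\]
We insert these bounds in Proposition~\ref{prop:energy}, applied on each $[t_1,t]$. We absorb the $o(1)$ term and apply
Gronwall's inequality to $\sup_{[t_1,t]}N^2$. The result is $N\le C\Gamma^CN(t_1)$ on $[t_1,t_2]$.

Since the number of intervals is bounded, $N\le C\Gamma^C\rho_0$ on $J$. We choose $C_1$ and $\nu_1$ so that this
is at most $\varrho/2$. A continuity argument now proves (\ref{eq:first}).

\subsection{Later times}\label{sec:late}

Suppose now that $T>T_0$, and keep the assumption $\varrho\le\kappa\se$. Put $\beta=z(T_0)/T_0$ and
\[
 s_0=\frac D{T_0}=\frac{D\varrho}{\kappa\La}\ge\varrho .
\]
We claim that
\begin{equation}\label{eq:late}
 N+W^{1/2}+|\dot z-\beta|\ls s_0\qquad\mbox{for all }t\ge T_0 .
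\end{equation}
By (\ref{eq:first}) this is true at $T_0$. If $s_0\ge\se$ it follows from (\ref{eq:orb}).
So assume $s_0<\se$, which implies $|\beta|\ls\se$.

Let $a\ge120$ be a large constant. For $i=1,2$, order the numbers $\beta_j^i$ and consider the differences of
consecutive ones. There are $2m-2$ differences in all. Hence for some
$s_1\in\{s_0,as_0,\dots,a^{2m}s_0\}$ none of them lies in $(s_1,as_1]$.

We take as gaps the pairs of consecutive lines $t\beta_j^i$ whose slopes differ by more than $as_1$,
and define $\mathbf c^0$ as before. All these gaps have $\dot d>0$. Since $as_1t\ge aD\ge120\La$, they form a
frame as long as
\begin{equation}\label{eq:boot}
 |z(t)-t\beta|\le as_1t/12 .
\end{equation}
Moreover $|\mathbf c-\beta|\ls s_1$. So $N^2+h_{\mathbf c}\ls s_1^2$ at time $T_0$, with a constant independent of $a$.

As long as (\ref{eq:boot}) holds, Proposition~\ref{prop:energy} and $h_{\mathbf c}\ge0$ give
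$N^2+h_{\mathbf c}\ls s_1^2$. Since $|\dot z-p|\ls N$, it follows that
\[
 N+W^{1/2}+|\dot z-\beta|\le C_3s_1,\qquad|z-t\beta|\le C_3s_1t,
\]
with $C_3$ independent of $a$. Choose $a>12C_3$. Then (\ref{eq:boot}) never fails, and (\ref{eq:late}) follows.

\pf{Proof of Theorem~\ref{thm:1}}
Let $\nu=\nu_1+1$. By (\ref{eq:orb}), Lemma~\ref{lem:mom} and Proposition~\ref{prop:energy}, it suffices to show that
$N(T)\ls\Gamma\varrho$ for each finite $T$. If $\varrho>\kappa\se$, this follows from (\ref{eq:orb}). Otherwise
there are three cases.
\begin{itemize}
\item If $T\le T_0$, use (\ref{eq:first}).
\item If $T>T_0$ and $\se\,T\le D$, then $\Gamma\varrho\ge\varrho\se\,T_0/\La=\kappa\se$, and (\ref{eq:orb}) applies.
\item If $T>T_0$ and $\se\,T>D$, then $s_0\ls\Gamma\varrho$, and (\ref{eq:late}) applies. $\Box$
\end{itemize}

\subsection{Asymptotic velocities}

\pf{Proof of Theorem~\ref{thm:2}}
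Consider the gap $y=0$, $d=t$ in the direction $i$. For any $\sigma$ allowed in Lemma~\ref{lem:mono}, the function
$\cM$ is bounded and satisfies $\cM(t_2)\ge\cM(t_1)-Ct_1^{-c}$. Hence it converges as $t\to\infty$.

Every $\varphi\in C_c^\infty(-\frac14,\frac14)$ is a difference of two such $\sigma$. By (\ref{eq:cons}), the difference of
the corresponding $\cM$ is $\frac d{dt}\big(t\int\varphi(x_i/t)e\,dx\big)$. Consequently
\[
 \mu(\varphi):=\lim_{t\to\infty}\int\varphi(x_i/t)\,e\,dx
\]
exists. A disc of fixed radius about $z_j(t)$ contains energy at least $\g/2$, and $|\dot z|\ls\se$.
So $\mu(\varphi)\ge\g/2$ whenever $\varphi\ge0$ equals $1$ near a limit point of $z_j^i(t)/t$.
The total energy is finite, so there are only finitely many limit points. They form a connected set, so there is
exactly one. Thus $V$ exists.

For the estimates take $T=\infty$ in Section~\ref{sec:first}. If $\Gamma\varrho>\kappa\se$, they follow from
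(\ref{eq:orb}). Otherwise (\ref{eq:late}) gives $|V-\beta|\ls s_0\ls\rho(\infty)$, and with it the first
estimate for $t\ge T_0$. For $t\le T_0$, (\ref{eq:first}) gives $|\frac d{dt}(z/t)|\ls D/t^2$. Hence
$|\dot z-\beta|+W^{1/2}\ls D/t$, which completes the first estimate. The second follows by letting $t\to\infty$ in
$|h(t)-h(0)|\ls\rho(\infty)^2$. $\Box$

\section{Key properties}\label{sec:key}

\subsection{Static properties}\label{sec:static}

\pf{Proof of Lemma~\ref{lem:static}}
Put $f_j=|\psi_j|$ and ${\cal J}_j=\im(\bar\psi_j\nabla_{A_j}\psi_j)$. Each vortex solves the static equations, so
\begin{align*}
 [\E'(v)]_\psi&=-e^{\ii\chi}\sum_{j\ne l}\nabla_{A_j}\psi_j\cdot\nabla_{A_l}\psi_l\prod_{l'\ne j,l}\psi_{l'}
 +\lambda\psi_v\Big(\prod_jf_j^2-1-\sum_j(f_j^2-1)\Big),\\
 [\E'(v)]_A&=\sum_j\Big(1-\prod_{l\ne j}f_l^2\Big){\cal J}_j,\qquad
 G_v^*T_{jk}=\Big(1-\prod_{l\ne j}f_l^2\Big){\cal J}_j^k .
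\end{align*}
(The product of gradients in the first line is complex bilinear.) These expressions are
$O(\sum_{j\ne l}\w_j\w_l)$, and so is $LT_{jk}=\p^A_{jk}\E'(v)$. This proves part 1.

For a single vortex $u$, (\ref{eq:inner}) gives $\int S_{ik}=0$, that is,
$\lan\cD_iu,\cD_ku\ran=\g\delta_{ik}$. All other contributions to part 2 are
$O(\sum_{j\ne l}\|\w_j\w_l\|_1)$.

The density $e_0(v)$ is a polynomial, without constant term, in the functions
$f_j^2-1$, $\bar\psi_j\nabla_{A_j}\psi_j$, $|\nabla_{A_j}\psi_j|^2$ and $B_j$. The monomials that involve only indices
in $\cC$ add up to the density of $z_\cC$. A monomial involving both $\cC$ and its complement has an integral whose
$z$-gradient is $O(e^{-d/2})$. Since $W(z_\cC)$ is translation invariant, part 3 follows.

For part 4 let $r_j=\nabla_{z_j}W+c_*\sum_{l\ne j}\w(|z_{jl}|)\hat z_{jl}$, so that $\sum r_j=0$.
Order the numbers $z_j^i$ and sum by parts:
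\[
 \sum_jz_j^ir_j^i=\sum d\sum_{j\in\cC}r_j^i .
\]
Here $d$ runs over the differences of consecutive values, and $\cC$ is the set of indices above the given
difference. The inner sum is $o(W)$, and by part 3 it is also $O(e^{-d/2})$. Use the first bound for $d\le4R$ and the second
for $d>4R$. This gives $z\cdot\nabla W=-c_*\sum_{j<l}|z_{jl}|\w(|z_{jl}|)+o(RW)$. $\Box$

\subsection{Corrected momenta}\label{sec:mom}

\pf{Proof of Lemma~\ref{lem:mom}}
Fix $j,k$; the index $i$ is summed. Let $\phi$ be a smooth radial function of $(x-z_j)/\La$, equal to $1$ for
$|x-z_j|\le\La/3$ and to $0$ for $|x-z_j|\ge2\La/5$. Put
\begin{gather*}
 Y=T_{jk}+\phi\,\cD_kv=(1-\phi)T_{jk}-\phi\sum_{l\ne j}T_{lk},\\
 \tilde\w=\w_j{\bf1}_{|x-z_j|\ge\La/3}+\sum_{l\ne j}\w_l{\bf1}_{|x-z_j|\le2\La/5}.
\end{gather*}
Then $Y$ and its first two derivatives $\p^A$ are $O(\tilde\w)$. On the support of $\nabla\phi$, every $\w_l$ is $O(\tilde\w)$.
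By (\ref{eq:R}), $\|\tilde\w\|_2+\|\tilde\w\|_\infty\ls\e^{0.3}$. Define
\[
 I=\int\phi P_k+\lan\dot u,Y\ran=\g q_j^k-\lan\dot u,\phi(\cD_ku-\cD_kv)\ran=\g q_j^k+O(\se N).
\]
By (\ref{eq:cons}), $\dot I=I_1+I_2$, where
\begin{align*}
 I_1&=\int\p_i\phi\,S_{ik}(u)-\lan\E'(u),Y\ran,\\
 I_2&=\int\p_i\phi\,\big[\Theta_{ik}(\dot u)+\dot z_j^i\,\dot u\cdot\cD_ku\big]+\lan\dot u,\dot Y\ran .
\end{align*}
Call a term {\it admissible} if it is $O((\La^{-1}+W/\e)N^2)$. Recall that $N\ge\e\La^{1/2}$.

{\it The term $I_1$.} By (\ref{eq:inner}), the functional $\Sigma(u)=\int\p_i\phi\,S_{ik}(u)$ equals
$\lan\E'(u),\phi\cD_ku\ran$ on smooth fields. We use this form to compute its value and first variation at $v$,
and the original form to bound the remainder:
\[
 \Sigma(u)=\lan\E'(v)+L\xi,\phi\cD_kv\ran+O\big(\|\E'(v)\|_2\|\xi\|_v+\La^{-1}\|\xi\|_v^2\big).
\]
By (\ref{eq:nl}), $\lan\E'(u),Y\ran=\lan\E'(v)+L\xi,Y\ran+O(\e^{0.3}N^2)$. Since $\phi\cD_kv-Y=-T_{jk}$,
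Lemma~\ref{lem:static}(1) gives
\[
 I_1=-\p_{z_j^k}W+O\big(R^{1/4}WN+\La^{-1}N^2\big).
\]
The error is admissible by (\ref{eq:R}).

{\it The term $I_2$.} Write $\dot u=q\cdot T+\eta$ and make three changes.
\begin{itemize}
\item Replace $\cD_ku$ by $\cD_kv$. This costs $O(\se(\e^{0.8}+N)N)$.
\item Replace $\dot z$ by $q$, and $\dot Y$ by $q\cdot\p^AY$. This costs $O(\e^{0.8}(|\dot z-q|+\|\alpha\|_2))$.
\item Drop $\Theta_{ik}(\eta)$. This costs $O(\La^{-1}N^2)$.
\end{itemize}
All three errors are admissible by (\ref{eq:mod}). What remains has the form $I_0+\lan\eta,Z\ran$, where
\[
 I_0=\int\p_i\phi\,\big[\Theta_{ik}(q\cdot T)+q_j^i\,(q\cdot T)\cdot\cD_kv\big]+\lan q\cdot T,q\cdot\p^AY\ran .
\]
The field $Z$ is linear in $q$. Its coefficients are gauge covariant functions of $(z,\chi)$ which, together with their
derivatives $\p^A$, are $O(\tilde\w)$. By (\ref{eq:dt}) and (\ref{eq:mod}),
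$\|Z\|_2\ls\e^{0.8}$ and $\|\dot Z\|_2\ls\e^{1.3}$.

Consider first the expression $I_0$ for the $j$-th vortex alone. It is a quadratic form in $q_j$. The vortex and $\phi$
are symmetric under rotation by $\pi$ about $z_j$, up to a constant gauge transformation. This rotation
changes the signs of both $q_j$ and $I_0$, so the form vanishes. Every other term of $I_0$ has an integrand bounded by
$C\e\,\w_j\w_l$, or by $C\e\,\w_l\w_{l'}{\bf1}_{|x-z_j|\le2\La/5}$, with $l,l'\ne j$. Hence
$|I_0|\ls\e(RW+\e^{1.1})$, which is admissible.

Finally, $\dot\xi=\eta-(\dot z-q)\cdot T-G_v\alpha$, so
\[
 \lan\eta,Z\ran=\frac d{dt}\lan\xi,Z\ran+O\big(\e^{0.8}(|\dot z-q|+\|\alpha\|_{H^1})+\e^{1.3}N\big).
\]
This error is admissible too. Thus $p_j^k:=\g^{-1}(I-\lan\xi,Z\ran)$ satisfies the first and third
estimates of the lemma. The second follows from the first and (\ref{eq:mod}). $\Box$

\subsection{Positivity of the averaged pressure}

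In this section and the next, $u$ is any solution, for any $\lambda>0$. Constants depend on $\lambda$ and on an upper bound for $\cH$.
The pressure on a wall $x_1={\rm const}+\theta t$ is
\[
 \Pi^\theta=\Pi_{11}-2\theta P_1+\theta^2e .
\]
We use a bar, as in $\overline\Pi{}^\theta(t,x_1)$, for the integral over $x_2$.

\begin{prop}[pressure]\label{prop:pressure}
There are $c,C>0$ such that for $\tau\ge1$, $|\theta|\le2$ and all $t_0,y_0$,
\[
 \int_{-\tau}^\tau(\tau-|t|)\,\overline\Pi{}^\theta(t_0+t,y_0+\theta t)\,dt
 \ge-C\tau^{1-c}\int_{|x_1-y_0|\le10\tau}e(t_0,x)\,dx .
\]
\end{prop}

We deduce this from the corresponding statement for very small energy, which is proved in the appendix.

\begin{lem}[small fields]\label{lem:small}
There is $n_0\ge1$ such that the following holds for $w\ge1$ and $|\theta|\le2$. Let $I$ be a time interval of length $2w$ and
$\Omega$ a disc of radius $5w$. Let $\vartheta$ be smooth, real and compactly supported in the interior of $I\times\Omega$, with
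$|\vartheta|+w|\nabla_{t,x}\vartheta|\ls1$. If $\int_\Omega e\le\mu^2\le w^{-2n_0}$ for all $t\in I$, then
\[
 \iint\vartheta^2\,\Pi^\theta\,dx\,dt\ge-C\mu^2 .
\]
\end{lem}

\pf{Proof of Proposition~\ref{prop:pressure}}
Take $t_0=y_0=0$, and denote the last integral in the statement by $E$. We may assume $E>0$. Put $y=x_1-\theta t$.
By (\ref{eq:cons}) there is a $C^2$ function $g(t,y)$ with
\[
 g_{yy}=\bar e,\qquad g_{ty}=\theta\bar e-\bar P_1,\qquad g_{tt}=\overline\Pi{}^\theta .
\]
We must show that
\begin{equation}\label{eq:conv}
 g(\tau,0)+g(-\tau,0)-2g(0,0)\ge-CE\tau^{1-c}.
\end{equation}

By finite propagation speed, $\int_{|y|\le2\tau}|\nabla^2g|\,dy\ls E$ for $|t|\le2\tau$. So on the square $|t|,|y|\le2\tau$,
the oscillation of $\nabla g$ in $y$ is $O(E)$, and its mean over $y$ has time derivative $O(E/\tau)$.
After subtracting an affine function, we therefore have $|\nabla g|\le C_4E$ on this square. In particular (\ref{eq:conv}) holds for
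bounded $\tau$, and we may take $\tau$ large. Set
\[
 w=\tau^{1/(2n_0+2)},\qquad\beta=Ew^{1/2}/\tau .
\]
Fix $\vartheta_0\in C_c^\infty(-1,1)$ with $\int\vartheta_0^2=1$. Let $\tilde g$ be the convolution of $g$ with
$w^{-2}\vartheta_0^2(-t/w)\vartheta_0^2(-y/w)$. Then $|\tilde g-g|\ls Ew$.

{\it Step 1: an implication.} We claim that at any point of $[-\tau,\tau]^2$,
\begin{equation}\label{eq:imp}
 \tilde g(t,y+20w)+\tilde g(t,y-20w)-2\tilde g(t,y)\le\beta(20w)^2
 \quad\Longrightarrow\quad\tilde g_{tt}(t,y)\ge-\frac{C_5\beta}w .
\end{equation}
The second difference on the left is an average, over times $t'\in I=[t-w,t+w]$, of the integral of
$g_{yy}=\bar e\ge0$ against a weight. This weight is at least $10w$ within distance $9w$ of $y$.
So at some time $t'\in I$ the strip $|x_1-y-\theta t|\le7w$ carries energy at most $40\beta w$.

For $a\in\R$, let $\mu_a^2$ be the energy at time $t'$ in the disc of radius $7w$ about $(y+\theta t,a)$.
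Throughout $I$, it bounds the energy in the concentric disc of radius $5w$. We have
$\int\mu_a^2\,da\ls\beta w^2$ and, for large $\tau$,
\[
 \mu_a^2\le40\beta w=40Ew^{-2n_0-1/2}\le w^{-2n_0}.
\]
Apply Lemma~\ref{lem:small} to
\[
 \vartheta_a(t'',x)=\vartheta_0\Big(\frac{t''-t}w\Big)\vartheta_0\Big(\frac{x_1-\theta t''-y}w\Big)
 \vartheta_0\Big(\frac{x_2-a}w\Big).
\]
This gives $\tilde g_{tt}(t,y)=w^{-3}\int da\iint\vartheta_a^2\Pi^\theta\ge-C\beta/w$, which proves (\ref{eq:imp}).

{\it Step 2: a maximum principle.} Let $\ell(t)$ be the affine function with $\ell(\pm\tau)=\tilde g(\pm\tau,0)$. On
$[-\tau,\tau]^2$ consider
\[
 f(t,y)=\tilde g(t,y)-\ell(t)-\frac\beta2y^2-\frac{C_5\beta}w(\tau^2-t^2).
\]
At a maximum point $f(t,y)\ge f(t,0)$, so $|y|\le2C_4E/\beta\le\tau/2$. Comparing with $f(t,y\pm20w)$, we see that the hypothesis
of (\ref{eq:imp}) holds there. Hence $f_{tt}>0$ at that point, which forces $t=\pm\tau$.

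For $t=\pm\tau$ we have $f\le C_4E|y|-\beta y^2/2\ls E^2/\beta$. Thus $f(0,0)\ls E^2/\beta$, and so
\[
 \tilde g(0,0)-\ell(0)\le C\Big(\frac{E^2}\beta+\frac{\beta\tau^2}w\Big)=2CE\tau w^{-1/2}.
\]
Together with $|\tilde g-g|\ls Ew$, this proves (\ref{eq:conv}). $\Box$

\subsection{Monotonicity}\label{sec:mono}

\pf{Proof of Lemma~\ref{lem:mono}}
Take $i=1$. Put $r=(x_1-y)/d$ and $\theta_r=\dot y+r\dot d$. Then
\[
 (\p_1^2s,\ \p_t\p_1s,\ \p_t^2s)=\frac{\dot d}d\,\sigma''(r)\,(1,-\theta_r,\theta_r^2),
\]
so (\ref{eq:cons}) gives
\[
 \dot\cM(t)=\dot d\int\sigma''(r)\,\overline\Pi{}^{\theta_r}\big(t,y(t)+rd(t)\big)\,dr .
\]
This implies the first claim.

Now let $\dot d\ge0$, and suppose first that $d(t_2)\le2d(t_1)$. Put $\tau=d(t_1)^{1/2}$, and let $\cM_\tau$ be the convolution of $\cM$ with
$\tau^{-2}(\tau-|t|)_+$. For fixed $r$, the path $y(t)+rd(t)$ is a line of slope $\theta_r$. Apply
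Proposition~\ref{prop:pressure} along each of these lines. A given point $x$ lies within $10\tau$ of the line only for a set of $r$ of
measure $O(\tau/d)$. Hence, on $[t_1,t_2]$,
\[
 \dot\cM_\tau\ge-C\dot d\,\tau^{-1-c}\,\frac\tau d\,\sE=-C\tau^{-c}\,\frac{\dot d}d\,\sE .
\]
By the first claim and finite propagation speed,
\[
 |\cM_\tau(t)-\cM(t)|\ls\tau\,\sE(t)/d(t)\le\sE(t)/\tau .
\]
Since $\int\dot d/d\le\log2$, integration gives the second claim in this case, with a smaller exponent $c$.
In general, divide $[t_1,t_2]$ into intervals on which $d$ doubles, and sum the geometric series. $\Box$

\subsection{The reduced system}\label{sec:ode}

\pf{Proof of Lemma~\ref{lem:rep}}
For part 1 differentiate $\sum_{j<l}\hat z_{jl}\cdot b_{jl}$, where $b_{jl}=b_j-b_l$. Let $\perp$ denote the component orthogonal to
$z_{jl}$. Differentiating $\hat z_{jl}$ produces
\[
 \dot z_{jl}^\perp\cdot b_{jl}^\perp/|z_{jl}|\ge-C\varrho^2/\La .
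\]
With $n_j=\sum_{l\ne j}\hat z_{jl}$, differentiating $b$ produces
\[
 \sum_jn_j\cdot\dot b_j=\frac{c_*}\g\sum_{j<l}\w(|z_{jl}|)\,\hat z_{jl}\cdot(n_j-n_l)+o(W).
\]
The map $x\mapsto x/|x|$ is monotone, so $\hat z_{jl}\cdot(n_j-n_l)\ge2$. The derivative is thus at least
$cW-C\varrho^2/\La$, and part 1 follows by integration.

The function $H=\frac\g2|b|^2+W$ satisfies $|\dot H|=|\nabla W\cdot(\dot z-b)|\ls\varrho W$. By part 1, its oscillation on $J$ is
$O(\varrho(\sup H^{1/2}+\varrho))$. This gives part 2.

For part 3, by time reversal we may take $t\ge t_*=0$. Let $y=z-tb$ and $Q=\frac\g2|y|^2+t^2W$. Then
\[
 \dot Q=t(z\cdot\nabla W+2W)+(\g y+t^2\nabla W)\cdot(\dot z-b)\le-c\La tW+C\varrho\,Q^{1/2}.
\]
Here we used Lemma~\ref{lem:static}(4), and $t\varrho\le\kappa\La$ with $\kappa$ small. Integration gives
$Q^{1/2}\ls D_*$ and $\La\int tW\ls D_*^2$. Since $t|\dot z-b|\le\La$, part 3 follows. $\Box$

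\pf{Proof of Lemma~\ref{lem:lines}}
It suffices to find on each interval $I$ a constant $\beta$ with $\int_I|\dot z-\beta|\ls\La$. One can then take for $t_I$ a minimum
point of $|\dot z-\beta|$. This property passes to subintervals. We argue by induction on the number $n$ of centres.

The mean of the $b_j$ is constant, and the mean of the $\dot z_j$ differs from it by at most $\varrho$. This settles
$n=1$. It also allows us to subtract the means and assume $\sum z_j=\sum b_j=0$. Any such configuration can be split into two
non-empty groups at distance at least $c_0|z|$ from each other, for a constant $c_0>0$.

Let $t_*=0$ be a minimum point of $|z|$ on $J$, and put $r_*=|z(0)|$. By symmetry we treat only $t\ge0$.
Let $a_1,a_2$ be large constants.

Suppose $r_*\le a_1\La$. Take for $\beta$ the final value of $b$. By Lemma~\ref{lem:rep}(3),
\[
 \int|b-\beta|\,dt\le\int t|\dot b|\,dt\ls\int tW\,dt\ls\La ,
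\]
and we are done.

Suppose $r_*>a_1\La$. Then $|z-t\dot z|\le C_6r_*$, with $C_6$ independent of $a_1$ and $a_2$. Let $t_1$ be the first time at which
$|z|=a_2r_*$, or the end of $J$ if there is none. For $t\ge t_1$,
\[
 |z(t)/t-z(t_1)/t_1|\le C_6r_*/t_1 .
\]
If $a_2$ is large, the two groups found at time $t_1$ therefore stay at distance at least $r_*$ from then on.

At time $t_1$, Lemma~\ref{lem:rep}(3) gives $|b|+W^{1/2}\ls r_*/t_1$. Also $\varrho\le r_*/t_1$. So
Lemma~\ref{lem:rep}(2) gives $|\dot z|\ls r_*/t_1$ on $[0,t_1]$. We can thus cut $[0,t_1]$ into a bounded number of intervals, on each of
which $z$ moves by at most $c_0r_*/4$. Since $|z|\ge r_*$, on each of them there is a fixed splitting into two groups at
distance at least $c_0r_*/2$.

If $a_1$ is large, all these distances exceed $20\La$. By Lemma~\ref{lem:static}(3), the force between the groups is then
$O(\e^{10})$. Discarding it changes $b$ by $O(\e^{10}|J|)\le\varrho$. So, after halving the intervals, each group satisfies
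(\ref{eq:ode}) with its own interaction energy and with $2\varrho$ in place of $\varrho$. Apply the induction hypothesis to both groups and take the
common refinement of the resulting partitions. $\Box$

\section{Appendix: Proof of Lemma~\ref{lem:small}}

Greek indices run over $0,1,2$ and are raised with the metric $\mathbf m={\rm diag}(-1,1,1)$.
Powers $w^C$ have absolute exponents. To avoid a clash with the indices, we write $\mu_0$ for the number $\mu$ of the lemma.

{\it Step 1: a local gauge.} For each $t\in I$, let $\nabla\zeta$ be the $L^2(\Omega)$-orthogonal projection of $A$ onto gradients,
with $\int_\Omega\zeta=0$. Replace $(\psi,A)$ by $(e^{-\ii\zeta}\psi,A-\nabla\zeta)$, and put $A_0=-\dot\zeta$.
The quantities $\Psi_\mu=(\p_\mu-\ii A_\mu)\psi$ and $F_{\mu\nu}=\p_\mu A_\nu-\p_\nu A_\mu$ have $L^2(\Omega)$ norms
$O(\mu_0)$.

The new $A$ is divergence free and tangent to $\p\Omega$, with curl $B$. Also $-\nabla A_0$ is the gradient part of
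$(F_{01},F_{02})$, and $A_0$ has mean zero. Hence $\|A_\mu\|_{H^1(\Omega)}\ls w^C\mu_0$.
Since $\|\psi\|_{L^4(\Omega)}\ls w^C$, it follows that $\|\p_\mu\psi\|_{L^2(\Omega)}\ls w^C\mu_0$.
We also have $\||\psi|-1\|_{L^2(\Omega)}\ls\mu_0$. After a constant phase rotation, Poincar\'e's inequality therefore gives
\begin{equation}\label{eq:loc}
 \|\psi-1\|_{L^4(\Omega)}+\|A_\mu\|_{L^4(\Omega)}\ls w^C\mu_0\qquad(t\in I).
\end{equation}

{\it Step 2: a linear system.} Write $\Psi_\mu=h_\mu-\ii a_\mu$ with $h_\mu,a_\mu$ real, and put $h=\frac12(|\psi|^2-1)$.
The field equations and the definitions give
\begin{gather*}
 \p^\mu\Psi_\mu=2\lambda h\psi+\ii A^\mu\Psi_\mu,\qquad
 \p_\mu\Psi_\nu-\p_\nu\Psi_\mu=-\ii F_{\mu\nu}\psi+\ii(A_\mu\Psi_\nu-A_\nu\Psi_\mu),\\
 \p_\mu h=\re(\bar\psi\Psi_\mu),\qquad\p^\mu F_{\mu\nu}=-\im(\bar\psi\Psi_\nu),\qquad dF=0 .
\end{gather*}
By (\ref{eq:loc}), the vector $U=(h,h_\mu,a_\mu,F_{\mu\nu})$ therefore satisfies
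\begin{equation}\label{eq:lin}
\begin{gathered}
 \p_\mu h=h_\mu,\qquad\p_\mu h_\nu=\p_\nu h_\mu,\qquad\p^\mu h_\mu=2\lambda h,\\
 \p_\mu a_\nu-\p_\nu a_\mu=F_{\mu\nu},\qquad\p^\mu a_\mu=0,\qquad\p^\mu F_{\mu\nu}=a_\nu,\qquad dF=0,
\end{gathered}
\end{equation}
up to errors of size $w^C\mu_0^2$ in $L^{4/3}(\Omega)$ at each time. Choose $n_0$ so that this is $O(\mu_0/w)$.
Then $\vartheta U$ satisfies (\ref{eq:lin}) on $\R^{1+2}$ up to an error $f$, and
\begin{equation}\label{eq:Uf}
 \|\vartheta U\|_{L^2_tL^2_x}\ls w^{1/2}\mu_0,\qquad\|f\|_{L^2_tH^{-1}_x}\ls w^{-1/2}\mu_0 .
\end{equation}

The pressure is exactly a quadratic form ${\cal Q}(U)$. Indeed $\Pi^\theta={\cal T}_{11}+2\theta{\cal T}_{01}+\theta^2{\cal T}_{00}$, where
\begin{align*}
 {\cal T}_{\mu\nu}={}&h_\mu h_\nu-\mathbf m_{\mu\nu}\big(\tfrac12h_\alpha h^\alpha+\lambda h^2\big)\\
 &+a_\mu a_\nu+F_{\mu\alpha}F_\nu{}^\alpha-\mathbf m_{\mu\nu}\big(\tfrac12a_\alpha a^\alpha+\tfrac14F_{\alpha\beta}F^{\alpha\beta}\big).
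\end{align*}
We extend ${\cal Q}$ to complex vectors as a Hermitian form.

{\it Step 3: plane waves.} Consider exact plane-wave solutions of (\ref{eq:lin}), with wave vector $k_\mu$.
For the $h$-equations, $h_\mu=\ii k_\mu h$ and $k_\mu k^\mu=-2\lambda$. The first line of ${\cal T}_{\mu\nu}$ then equals $k_\mu k_\nu|h|^2$.

For the $a$-equations, $F_{\mu\nu}=\ii(k_\mu a_\nu-k_\nu a_\mu)$, $k^\mu a_\mu=0$ and $k_\mu k^\mu=-1$. The second line then equals
$k_\mu k_\nu\,\bar a_\alpha a^\alpha$. Here $\bar a_\alpha a^\alpha\ge0$, because $a$ is orthogonal to a timelike vector.

Each line therefore contributes a nonnegative multiple of $(k_1+\theta k_0)^2$ to ${\cal Q}$. So ${\cal Q}\ge0$ on such amplitudes,
even if the two groups of fields have different wave vectors.

{\it Step 4: comparison with plane waves.} Let $\hat U(\tau,\mathbf k)$ be the space-time Fourier transform of $\vartheta U$.
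For $\mathbf k\ne0$, denote by subscripts $\parallel$ and $\perp$ the components of $(a_1,a_2)$ and of $E=(F_{01},F_{02})$ along
$\mathbf k$ and along its rotation by $\pi/2$. The system (\ref{eq:lin}) splits into three blocks
\[
 \ii\tau X=nY,\qquad\ii\tau Y=-\sum_r\bar n_rX_r,\qquad n\wedge X=0,
\]
each satisfied by $\hat U$ up to $O(|\hat f|)$. The blocks are
\[
\begin{array}{lll}
 X=(\sqrt{2\lambda}\,h,h_1,h_2),&Y=h_0,&n=(\sqrt{2\lambda},\ii k_1,\ii k_2);\\
 X=(a_\perp,B),&Y=E_\perp,&n=(1,\ii|\mathbf k|);\\
 X=(-E_\parallel,a_0),&Y=a_\parallel,&n=(1,\ii|\mathbf k|).
\end{array}
\]
In each block write $X=X_0\,n/|n|+X'$, with $X'$ orthogonal to $n$. Then
\[
 |X'|\ls|\hat f|/|n|,\qquad|\tau\pm|n||\,|X_0\pm\ii Y|\ls|\hat f| .
\]
Choose the sign $\pm$ to be that of $\tau$. Let $\hat U'$ be the vector obtained from $\hat U$ by setting $X'$ and $X_0\pm\ii Y$ equal to zero in
each block. Then $|\hat U'|\ls|\hat U|$ and $|\hat U-\hat U'|\ls|\hat f|/(1+|\mathbf k|)$.

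The vector $\hat U'$ consists of amplitudes of exact plane waves with frequencies $\pm|n|$, and $|n|$ is the same in the last two blocks.
By Step 3, ${\cal Q}(\hat U')\ge0$. Consequently
\[
 {\cal Q}(\hat U)\ge-C|\hat U||\hat f|/(1+|\mathbf k|).
\]
Plancherel's theorem and (\ref{eq:Uf}) now give $\iint\vartheta^2\Pi^\theta\ge-C\mu_0^2$. $\Box$

\end{document}
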